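\documentclass[12pt,english,a4paper]{smfart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,smfthm,amssymb}
\usepackage[headings]{fullpage}

\def\Q{{\bf Q}} \def\Z{{\bf Z}} \def\F{{\bf F}}
\def\A{{\bf A}} \def\E{{\bf E}} \def\W{{\bf W}}
\def\OO{{\mathcal O}} \def\Ob{{\breve{\mathcal O}}} \def\Qp{{\Q_p}}
\def\At{{\widetilde{\bf A}}} \def\Atplus{{\widetilde{\bf A}^+}}
\def\Et{{\widetilde{\bf E}}} \def\Etplus{{\widetilde{\bf E}^+}}
\def\Gal{\mathrm{Gal}} \def\Aut{\mathrm{Aut}} \def\End{\mathrm{End}}
\def\GL{\mathrm{GL}} \def\Fr{\mathrm{Fr}} \def\Nm{\mathrm{Nm}}
\def\ord{\mathrm{ord}} \def\pol{\mathrm{pol}} \def\hgt{\mathrm{ht}}
\def\LT{\mathrm{LT}} \def\Frac{\mathrm{Frac}}

\title{Automorphisms of iterated extensions and Lubin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a noninvertible $p$-adic power series with purely inseparable reduction comes from a formal group if and only if the fields generated by the points of one backward orbit have unboundedly many automorphisms. No commuting series is assumed, and the hypothesis on the reduction cannot be removed. It follows that the Galois condition in Poyeton's criterion characterizes the Lubin-Tate case by itself, and that Lubin's conjecture holds.
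\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a finite extension $K$ of $\Qp$, and a series $P\in T\cdot\OO_K[\![T]\!]$ whose Weierstrass degree $d$ satisfies $2\le d<\infty$. We view $P$ as a self-map of the open unit disk. A \emph{$P$-consistent sequence} is a sequence $(\alpha_n)_{n\ge0}$ in $\mathfrak m_{\overline K}$, not identically zero, such that $P(\alpha_{n+1})=\alpha_n$. We say that $P$ \emph{comes from} a one-dimensional formal group $S$, defined over the integers of a finite extension $E$ of $K$, if it is semiconjugate to an endomorphism $P_S$ of $S$ in the sense of \cite{Li97}:
$$P\circ h=h\circ P_S\quad\text{for some } h\in T\cdot\OO_E[\![T]\!] \text{ with } h\not\equiv0 \bmod \mathfrak m_E.$$
The following statement is a precise form of a prediction of Lubin \cite{Lub94}.

\begin{conj}\label{conj}
If $P$ commutes with a series $U\in T\cdot\OO_K[\![T]\!]$ such that $U'(0)$ is a unit of infinite order, then $P$ comes from a formal group $S$, and one can choose $S$ and $h$ so that $U\circ h=h\circ U_S$ for an endomorphism $U_S$ of $S$.
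\end{conj}

Specter \cite{Spe18} and Berger \cite{Ber17,Ber19} proved cases of this conjecture over $\Z_p$, and for large commuting families. Debaisieux \cite{Deb26} recently settled the case of height one with simple roots over any $K$. The closest work to ours is Poyeton's criterion \cite{Poy24}. It states that a pair $(P,U)$ as above comes from a Lubin-Tate group exactly when two conditions hold: some series $V$ commuting with $P$ makes $V\circ P$ a lift of a power of Frobenius, and some consistent sequence of roots of the iterates of $V\circ P$ generates Galois extensions of a finite extension of $K$. Poyeton deduces the conjecture for $P\equiv T^p$. Galois towers obtained by iterating a lift of Frobenius above a uniformizer had been classified by Berger \cite{Ber16}; see also \cite{Poy22}.

We give a criterion which covers all formal groups, which involves neither $U$ nor $V$, and in which ``Galois'' is weakened to ``having unboundedly many automorphisms''.

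\begin{theo}\label{main}
Let $(\alpha_n)$ be a $P$-consistent sequence. Then $P$ comes from a formal group and $\alpha_0$ is a root of an iterate of $P$ if and only if the following hold:
\begin{enumerate}
\item $d$ is a power of $p$ and $P \bmod \mathfrak m_K$ is a power series in $T^d$;
\item the order of $\Aut(K(\alpha_n)/K)$ is unbounded.
\end{enumerate}
In this case, one can choose $E$, $S$ and $h$ with the following properties:
\begin{enumerate}
\item[(a)] $h$ is invariant under a cyclic group of automorphisms of $S$ whose order is the Weierstrass degree of $h$;
\item[(b)] for every $U\in T\cdot\OO_K[\![T]\!]$ commuting with $P$, there is $U_S\in\End(S)$ such that $U\circ h=h\circ U_S$;
\item[(c)] for every finite $E'/E$, the order of $\Aut(E'(\alpha_n)/E')$ lies between two positive constant multiples of $d^{n/r}$, where $r=\hgt(S)/\mathrm{rank}_{\Z_p}\End(S)$.
\end{enumerate}
\end{theo}

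By a Lubin-Tate group we mean a formal group $S$ such that $\End(S)$ is the ring of integers of a field of degree $\hgt(S)$ over $\Qp$. This includes the relative groups of \cite{dS85}, which are the ones constructed in \cite{Poy24}. For these groups, no hypothesis on the reduction of $P$ is needed.

\begin{theo}\label{LT}
For a $P$-consistent sequence $(\alpha_n)$, the following are equivalent:
\begin{enumerate}
\item[(i)] $P$ comes from a Lubin-Tate group and $\alpha_0$ is a root of an iterate of $P$;
\item[(ii)] for some finite $E/K$, all the extensions $E(\alpha_n)/E$ are abelian;
\item[(iii)] for some finite $E/K$, infinitely many of the extensions $E(\alpha_n)/E$ are Galois;
\item[(iv)] for some finite $E/K$, the sequence $|\Aut(E(\alpha_n)/E)|/(d-1)^n$ is unbounded.
\end{enumerate}
\end{theo}

The conditions of theorem \ref{main} are easy to check when $U$ is given.

\begin{coro}\label{coro}
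Conjecture \ref{conj} is true.
\end{coro}

One might hope that condition (2) alone suffices in theorem \ref{main}. It does not.

\begin{theo}\label{example}
There is a series $P\in T\cdot\Z_p[\![T]\!]$, with $2\le d<\infty$, which does not come from a formal group, and such that every $P$-consistent sequence satisfies $|\Aut(\Qp(\alpha_n)/\Qp)|\ge p^{n-O(1)}$.
\end{theo}

The automorphisms in (2) need not be compatible as $n$ varies, so they do not directly act on a field of norms. We use them to show that a generic disk, in the sense of Dwork, is homogeneous and carries a formal group. This group is the twist of a constant one by a character $\eta$, and the main step is to prove that $\eta$ has finite order.

The embedding of the dynamical system into rings of periods follows \cite{Col02,CD15,Ber16,Poy24}. The end of the proof of proposition \ref{unstable} adapts the rank one argument of \cite{Cre87}, and proposition \ref{stable} uses periods of rank one Frobenius modules in the spirit of \cite{Kis06}. In \S 5 we borrow the orbifold weights of complex dynamics \cite{DH93} and a standard argument of Kummer theory \cite{Rib79}.

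\subsection*{Organization of the note}
Section 1 introduces the rings that we use, and section 2 studies the fields $K(\alpha_n)$. The generic formal group and the character $\eta$ are constructed in section 3, and section 4 shows that $\eta$ has finite order. The series $h$ is built in section 5. Section 6 completes the proofs of theorems \ref{main} and \ref{LT} and of corollary \ref{coro}. Theorem \ref{example} is proved in section 7.

\section{Rings of periods}

Let $\pi$ be a uniformizer of $K$, let $k$ be the residue field, and normalize the valuation by $v(\pi)=1$. We also write $v$ for Gauss valuations, and a bar for reduction modulo $\pi$. Put $W_K(\cdot)=\OO_K\otimes_{W(k)}W(\cdot)$, $\Ob=W_K(\overline k)$ and $R=\OO_K[\![T]\!]$.

In this section $P$ satisfies condition (1). Then $\delta:=v(P')\ge1$, and we put $Q=P'/\pi^\delta$. For $i\ge1$, applying $P$ turns a congruence modulo $\pi^i$ into one modulo $\pi^{i+1}$.

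Let $\E=k(\!(\overline T)\!)$, with absolute Galois group $G$ and inertia group $I$. Let $\Et$ be its completed algebraic closure, with valuation $v_\E$ and integers $\Etplus$. Put $\At=W_K(\Et)$ and $\Atplus=W_K(\Etplus)$. Extend the substitution $\overline T\mapsto\overline P(\overline T)$ to a $\overline k$-linear automorphism $\phi$ of $\Et$, which multiplies $v_\E$ by $d$, and then to $\At$.

The map $y\mapsto\phi^{-1}(P(y))$ is a $\pi$-adic contraction of the set of lifts of $\overline T$ in $\Atplus$. We identify $T$ with its fixed point, so that $\phi(f)=f\circ P$ for $f\in R$. Put $T_n=\phi^{-n}(T)$ and $R_n=\OO_K[\![T_n]\!]$, and let $\A_n$ be the $\pi$-adic completion of $R_n[1/T_n]$. By (1), we have $R_n/\pi=k[\![\overline T^{1/d^n}]\!]$. The rings $R_n$ and $\A_n$ are contained in
$$R_\infty=W_K(k[\![\overline T]\!]^{\rm perf})\quad\text{and}\quad \A_\infty=W_K(\E^{\rm perf})$$
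respectively, where the perfections are not completed. Induction on $i$ gives
\begin{equation}\label{inter}
\A_n\cap(\Atplus+\pi^i\At)=R_n+\pi^i\A_n\qquad(0\le n\le\infty),
\end{equation}
so that $\A_n\cap\Atplus=R_n$.

Let $\A\subset W_K(\E^{\rm alg})$ be the completed maximal unramified extension of $\A_0$. It is stable under $G$ and $\phi$, and $(\phi^{-n}\A)^G=\A_n$. By \'etaleness, the Taylor expansion $y\mapsto y(T+t)=\sum_i y^{[i]}t^i$ extends from $\A_0$ to a $G$-equivariant ring homomorphism $\A\to\A[\![t]\!]$. We write $y'=y^{[1]}$. If $y'=0$ then all the $y^{[i]}$ with $i\ge1$ vanish, so that $\overline y\in\bigcap_n(\E^{\rm sep})^{p^n}=\overline k$. By successive approximation $y\in\Ob$, and we call $y$ \emph{constant}.

For $y\in\At$, let $\pol_i(y)$ be the least integer $N\ge0$ such that $T^Ny\in\Atplus+\pi^i\At$. We call $y$ \emph{overconvergent} if $\pol_i(y)=O(i)$; such elements form a ring. If $y\in\Atplus$ and $v_\E(\overline y)\le c$ for an integer $c$, then $T^c\in(y,\pi)$, and hence
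\begin{equation}\label{pole}
\pol_i(y^{-N})\le c(N+i).
\end{equation}

Write $y\mapsto y(0)$ for the natural map $\Atplus\to\Ob$. On $R_n$ it is evaluation at $T_n=0$. An element $y\in\Atplus$ is \emph{primitive} of degree $v(y(0))$ if $\overline y\ne0$ and $y(0)\ne0$. We use the following results of Fargues and Fontaine \cite[\S2.2 and Th\'eor\`eme 2.4.1]{FF18}, which hold for any $p$-adic coefficient field in place of $K$.

\begin{theo}\label{FF}
A primitive element of degree $\nu\ge1$ is a product of $\nu$ primitive elements of degree one. If $\xi$ is primitive of degree one, then $\Atplus/\xi=\OO_C$, where $C$ is a complete algebraically closed extension of $K$ with tilt $\Et$.
\end{theo}

\section{Iterated extensions}

Let $(\alpha_n)$ be a $P$-consistent sequence and let $K_n=K(\alpha_n)$. We first normalize it as in \cite[Prop. 2.1]{Poy24}. We have $v(\alpha_n)\to0$, so that $v(\alpha_{n+1})=v(\alpha_n)/d$ for large $n$. Since $[K_{n+1}:K_n]\le d$, the normalized valuation of $\alpha_n$ in $K_n$ is eventually nonincreasing, hence eventually equal to some integer $m$. After dropping finitely many terms, every $K_{n+1}/K_n$ is therefore totally ramified of degree $d$, and $P^{\circ j}-\alpha_n$ is a unit times the minimal polynomial of $\alpha_{n+j}$ over $K_n$. We assume this from now on.

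If $E/K$ is finite Galois, the automorphisms of $K_n$ fixing $K_n\cap E$ extend to $E(\alpha_n)$. Hence
\begin{equation}\label{basechange}
|\Aut(K_n/K)|\le[E:K]\cdot|\Aut(E(\alpha_n)/E)|.
\end{equation}

\begin{prop}\label{sep}
If condition (1) fails, then $|\Aut(K_n/K)|=O((d-1)^n)$.
\end{prop}
\begin{proof}
Write $\overline P(T(1+\epsilon))/\overline P(T)=1+\sum_{j\ge1}a_j\epsilon^j$ with $a_j\in k[\![T]\!]$. If $q$ is the largest power of $p$ such that $\overline P\in k[\![T^q]\!]$, then $q<d$ and $a_q\ne0$. Thus $\beta=\min_{0<j<d}\ord(a_j)/(d-j)$ is finite.

Let $v(x)>0$ be small, and let $A_j$ be the coefficient of $\epsilon^j$ in $P(x(1+\epsilon))/P(x)$. For $0<j<d$, we have $v(A_j)=\ord(a_j)v(x)$ if $a_j\ne0$, and $v(A_j)\ge1-dv(x)$ otherwise. For $j\ge d$, we have $v(A_j)\ge0$. So $v(A_j)+j\beta v(x)\ge d\beta v(x)$ for all $j\geq1$, with equality for some $j<d$. Consequently $P$ maps
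$$\Delta(x)=\{x(1+\epsilon): v(\epsilon)>\beta v(x)\}$$
into $\Delta(P(x))$, with fibers of cardinality at most $d-1$. Only $O((d-1)^n)$ conjugates of $\alpha_n$ over $K_0$ therefore lie in $\Delta(\alpha_n)$.

Fix an integer $i>\beta m$. The $i$-th lower ramification subgroup of $\Aut(K_n/K_0)$ sends $\alpha_n$ into $\Delta(\alpha_n)$. Its index is bounded, since the residue field of $K_n$ is finite and independent of $n$.
\end{proof}

Assume (1) for the rest of the section. We have $v(P'(\alpha_n))=\delta+O(d^{-n})$. Let $\varpi_n$ be a uniformizer of $K_n$, and let $\mathfrak d_n$ be the valuation of the different of $K_n/K_0$. Write $\alpha_n=A_n(\varpi_n)$ with $A_n\in t\cdot\OO_{K_0}[t]$ of degree at most $d^n$. The next lemma allows us to treat $\alpha_n$ almost as a uniformizer.

\begin{lemm}\label{unif}
We have $v(A_n'(\varpi_n))\to0$ and $\mathfrak d_n=n\delta+O(1)$.
\end{lemm}
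\begin{proof}
Put $a_n=v(A_n'(\varpi_n))$ and take $n$ large. Then $A_n$ has Weierstrass degree $m$. The nonzero terms of $A_n'(\varpi_n)$ have distinct valuations, so $a_n\le v(m)+v(\alpha_n)$ is bounded.

Fix $j$ with $d^j>m$. By (1), the conjugates $\alpha'$ of $\alpha_{n+j}$ over $K_n$ satisfy $v(\alpha'-\alpha_{n+j})\ge d^{-j}$. Each of the $d^j$ conjugates $\varpi'$ of $\varpi_{n+j}$ thus satisfies $v(\varpi'-z)\ge1/(md^j)$ for one of the $m$ roots $z$ of $A_{n+j}-\alpha_{n+j}$ in the disk. Two conjugates share the same $z$, so $\mathfrak d_{n+j}-\mathfrak d_n\ge1/(md^j)$. Hence $\mathfrak d_n\to\infty$.

The annihilator of $\mathrm d\alpha_n$ in $\Omega_n=\Omega_{\OO_{K_n}/\OO_{K_0}}$ then has valuation $\mathfrak d_n-a_n>0$. For $n'=n+j$ with $j\geq1$ arbitrary, the map $\OO_{K_{n'}}\otimes\Omega_n\to\Omega_{n'}$ is injective by transitivity of the different, and $\mathrm d\alpha_n=(P^{\circ j})'(\alpha_{n'})\mathrm d\alpha_{n'}$. Therefore
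$$a_n-a_{n'}=v((P^{\circ j})'(\alpha_{n'}))-(\mathfrak d_{n'}-\mathfrak d_n).$$
This gives the estimate for $\mathfrak d_n$. By \cite[III, \S6]{Ser79}, the right-hand side is the valuation of a generator $c$ of the conductor of $\OO_{K_n}[\alpha_{n'}]$ in $\OO_{K_{n'}}$. So $a_n$ decreases to a limit $a\geq0$.

Both $c$ and $c\varpi_{n'}$ lie in $\OO_{K_n}[\alpha_{n'}]$, so $c\,\mathrm d\varpi_{n'}$ is a multiple of $\mathrm d\alpha_{n'}$ in $\Omega_{\OO_{K_{n'}}/\OO_{K_n}}$. This means that $a_n-a_{n'}\ge\min(a_{n'},\mathfrak d_{n'}-\mathfrak d_n)$. Letting $n'$ and then $n$ tend to infinity gives $a=0$.
\end{proof}

\begin{lemm}\label{triples}
Assume (1) and (2). There is a sequence of triples $(l,n,\sigma)$ with $l\to\infty$, $n-l\to\infty$, $\sigma\in\Aut(K_n/K_l)$ and $\sigma(\alpha_{l+1})\ne\alpha_{l+1}$. If $s_j=\sigma(\alpha_j)-\alpha_j$, then $v(s_j)\ge d^{l-j}$ for $l\le j\le n$, the valuation $v(s_{l+1})$ is bounded, and $v(s_n)\to0$.
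\end{lemm}
\begin{proof}
Each step of the filtration of $\Aut(K_n/K_0)$ by the groups $\Aut(K_n/K_l)$ has index at most $d$. If the order exceeds $d^{2N}$, there is a jump with $N\le l<n-N$. This gives the triples.

The lower bound for $v(s_j)$ follows from (1), and $v(s_{l+1})\le v(P'(\alpha_{l+1}))$. Condition (1) also gives $v(s_{j-1})\ge\min(v(s_j)+1,dv(s_j))$, whence $v(s_n)\to0$.
\end{proof}

\section{The generic formal group}

In sections 3, 4 and 5 we assume (1) and (2). For $W\in R$, put $W_T(t)=W(T+t)-W(T)$. Let $\ell_j(t)=(P^{\circ j})_T(t)/(P^{\circ j})'(T)$, so that
\begin{equation}\label{product}
\ell_j'(t)=\prod_{i<j}\frac{Q(P^{\circ i}(T+t))}{Q(P^{\circ i}(T))}.
\end{equation}
The coefficient of $t^N$ in $(P^{\circ i})_T$ has valuation at least $i\delta-v(N)$. The $\ell_j$ therefore converge coefficientwise to a series $\ell=t+\cdots$ with $\ell'\in\A_0[\![t]\!]^\times$. Let a superscript $(s)$ denote the effect of $y\mapsto y(T+s)$ on coefficients. Passing to the limit, we get
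\begin{equation}\label{ell}
\ell^{(s)}(t)=\frac{\ell(s+t)-\ell(s)}{\ell'(s)},\qquad \phi(\ell)\circ P_T=P'(T)\cdot\ell.
\end{equation}
The series $\ell$ converges on the open unit disk. It is unbounded, for otherwise the second identity would give $v(\ell)=\delta+v(\ell)$.

Fix a nonprincipal ultrafilter on the sequence of triples of lemma \ref{triples}. For a complete algebraically closed field $C\supset\overline K$, let $C^*$ be the ring of bounded sequences in $C$ indexed by the triples, modulo those tending to $0$ along the ultrafilter. It is a complete algebraically closed valued field containing $C$.

For an isometric $\OO_K$-linear embedding $x:\A_0\to C^*$, write $\ell_x=x(\ell)$. Call a pair of such embeddings \emph{independent} if the induced map from $\E\otimes_k\E$ to the residue field of $C^*$ is injective.

\begin{prop}\label{pair}
There are an independent pair $(x,x')$, an invertible series $H\in t\cdot\OO_{C^*}[\![t]\!]$ and a unit $\rho$ such that $\ell_x\circ H=\rho\,\ell_{x'}$.
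\end{prop}
\begin{proof}
For $f\in R$, put $x(f)=(f(\alpha_n))$ and $x'(f)=(f(\sigma\alpha_n))$. These maps are isometric and extend to $\A_0$. By lemma \ref{triples}, $v(s_n)\to0$ and $v(s_n)/v(\alpha_n)\to\infty$. If $f\in\OO_K[\![X,Y]\!]$ has nonzero reduction $Y^i(X^j\cdot\text{unit}+Y\cdots)$, then eventually $v(f(\alpha_n,s_n))=iv(s_n)+jv(\alpha_n)$, which tends to $0$. So the pair is independent.

Write $\varpi=\varpi_n$, $A=A_n$ and $\sigma\alpha_n=B(\varpi)$ with $B\in t\cdot\OO_{K_0}[t]$. Let $D$ be the minimal polynomial of $\varpi$ over $K_0$. We have $P^{\circ n}\circ A-\alpha_0=D\cdot D_1$ with $D_1$ integral, and $v(D_1(\varpi))$ is bounded by lemma \ref{unif}. Hence each fixed coefficient of $D(\varpi+t)$ has valuation at least $n\delta-O(1)$.

Let $j=n-l$. The series $P^{\circ j}\circ A-P^{\circ j}\circ B$ vanishes at $\varpi$, so it is an integral multiple of $D$. Evaluate it at $\varpi+t$ and divide by $(P^{\circ j})'(\alpha_n)$, which has valuation $j\delta+O(1)$. As $l\to\infty$, we find that
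$$\ell_j|_{T=\alpha_n}\big(A(\varpi+t)-A(\varpi)\big)-\frac{(P^{\circ j})'(\sigma\alpha_n)}{(P^{\circ j})'(\alpha_n)}\,\ell_j|_{T=\sigma\alpha_n}\big(B(\varpi+t)-B(\varpi)\big)$$
tends to $0$ coefficientwise. The fraction is a unit.

At $\alpha_n$ and $\sigma\alpha_n$, the denominators in \eqref{product} have uniformly bounded valuations, so the $i$-th factor tends to $1$ coefficientwise and uniformly as $i\to\infty$. The two specializations of $\ell_j$ thus define $\ell_x$ and $\ell_{x'}$ over $C^*$. We obtain $\ell_x\circ A^*=\rho\,\ell_{x'}\circ B^*$, with $A^*,B^*\in t\cdot\OO_{C^*}[\![t]\!]$ and $\rho$ a unit. By lemma \ref{unif}, $A^*$ is invertible. So is $B^*$, by comparison of linear terms.
\end{proof}

\begin{prop}\label{generic}
The formal group law $F(s,t)=\ell^{\circ-1}(\ell(s)+\ell(t))$ has coefficients in $\A_0$ and has finite height.
\end{prop}
\begin{proof}
For $s\in\mathfrak m_{C^*}$, the embedding $x_s:y\mapsto\sum x(y^{[i]})s^i$ has the same reduction as $x$, so $(x_s,x')$ is independent. Every independent pair induces the $\pi$-adic valuation on $\A_0\otimes_{\OO_K}\A_0$. By amalgamation of valued fields, some isometric embedding of $C^*$ into a complete extension of $C^*$ carries $(x,x')$ to $(x_s,x')$. Over this extension, proposition \ref{pair} holds for both pairs. Together with \eqref{ell}, this gives an automorphism $H_s$ of the open unit disk and a unit $\rho_s$ such that
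$$H_s(0)=s,\qquad \ell_x\circ H_s=\rho_s\ell_x+\ell_x(s).$$

Let $s$ run through a sequence with $|\ell_x(s)|\to\infty$, and work over a common extension. Call an automorphism $H$ of the disk a translation if $\ell_x\circ H-\ell_x$ is constant. If some $\rho_{s_0}$ is not $1$, the commutator of $H_{s_0}$ and $H_s$ is a translation with constant $(\rho_{s_0}-1)\ell_x(s)-(\rho_s-1)\ell_x(s_0)$. Otherwise the $H_s$ are translations. In both cases there are translations $H$ with $|\ell_x(H(0))|$ arbitrarily large, hence with $|H(0)|$ arbitrarily close to $1$.

Write $F(s,t)=\sum_i c_i(s)t^i$. Since $F(s,t)=\exp\big(\ell(t)\,\ell'(s)^{-1}\frac{\mathrm d}{\mathrm ds}\big)(s)$, we have $c_i\in\A_0[\![s]\!][1/p]$. A translation $H$ is determined by $H(0)$ and equals $\sum_i x(c_i)(H(0))t^i$. So $|x(c_i)|\le1$ at points approaching the boundary. By Weierstrass preparation over $\A_0$, we get $v(c_i)\ge0$.

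Finally, if $[p]_F\equiv0\bmod\pi$, then $\ell=p^{-1}\ell\circ[p]_F$ would be bounded.
\end{proof}

Enlarging $K$ does not change $F$. Using \eqref{basechange}, and normalizing $(\alpha_n)$ and choosing the triples anew, we now assume that $K/\Qp$ is Galois and contains all the extensions of $\Qp$ of degree at most $\hgt(F)$. For a formal group $S$ of this height over $\OO_K$, the derivative at $0$ identifies the absolute endomorphism ring $\End(S)$ with an order in a field $M$ of degree dividing $\hgt(S)$ \cite[Thm. 2.3.2]{Lub64}. So $M\subset K$, and every endomorphism $[\mu]$ is defined over $\OO_K$. Fix $g_0\in G$ inducing the Frobenius of $\overline k/k$.

\begin{prop}\label{constant}
There are a formal group $S$ over $\OO_K$ and an isomorphism $\iota:F\to S$ over $\A$ which is fixed by $g_0$. If $b=1/\iota'(0)$, then
\begin{equation}\label{iota}
\log_S(\iota(t))=\frac{\ell(t)}b=\int_0^t\frac{\mathrm ds}{b(T+s)}.
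\end{equation}
There is a continuous character $\eta:G\to\End(S)^\times$ with $g(b)=\eta(g)^{-1}b$, and $\eta(G)=\eta(I)$.
\end{prop}
\begin{proof}
Over $\E^{\rm sep}$, the law $\overline F$ is isomorphic to a law defined over $\F_p$ \cite[Thm. IV]{Laz55}. Let $\Gamma_u$ be the universal deformation of the latter over $\Z_p[\![u_1,\dots,u_{\hgt(F)-1}]\!]$. By \cite[Thm. 3.1]{LT66}, a lift of this law to a complete noetherian local ring is isomorphic to $\Gamma_u$ for a unique $u$ by an isomorphism reducing to the identity, and that isomorphism is unique. We thus get $\iota:F\to\Gamma_u$ with $u_i\in\pi\A$.

By \eqref{ell}, $t\mapsto F(s,t)-s$ is an isomorphism $F\to F^{(s)}$ over $\A[\![s]\!]$ which is the identity modulo $s$. Uniqueness gives $u(T+s)=u$ and $\iota^{(s)}(F(s,t)-s)=\iota(t)$. So $\Gamma_u$ is defined over $\Ob$, and differentiating at $t=0$ gives $\ell'(s)=b/b(T+s)$. This proves \eqref{iota} for $\Gamma_u$, and shows that $b'/b=-\ell''(0)\in\A_0$. Hence $g(b)/b$ is constant for all $g\in G$, and $g(\iota)\circ\iota^{\circ-1}$ is defined over $\Ob$.

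The maps $c\mapsto g_0(c)/c$ on $\Ob^\times$ and $c\mapsto g_0(c)-c$ on $\Ob$ are surjective. We can therefore find, degree by degree, an invertible $\vartheta\in t\cdot\Ob[\![t]\!]$ such that $g_0$ fixes $\vartheta\circ\iota$. Replace $\iota$ by $\vartheta\circ\iota$. Its target $S$ is then defined over $\OO_K$, formula \eqref{iota} still holds, and $g(\iota)\circ\iota^{\circ-1}=[\eta(g)]$ with $\eta(g_0)=1$.
\end{proof}

\begin{lemm}\label{endo}
Let $W\in T\cdot R$ with $\overline W\ne0$, and let $\psi$ be an endomorphism of $\A$ extending $f\mapsto f\circ W$. If $\mu=W'b/\psi(b)$ is constant, then $\mu\in\End(S)$ and $\psi(\iota)\circ W_T=[\mu]\circ\iota$.
\end{lemm}
\begin{proof}
By \eqref{iota} and the chain rule, the derivative of $\log_S\circ\,\psi(\iota)\circ W_T$ is $W'(T+t)/\psi(b)(T+t)=\mu/b(T+t)$. So the integral series $\psi(\iota)\circ W_T\circ\iota^{\circ-1}$ equals $\exp_S(\mu\log_S)$.
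\end{proof}

Differentiating the second identity of \eqref{ell} twice at $t=0$ shows that $\lambda=P'b/\phi(b)$ is constant. Thus
\begin{equation}\label{lambda}
\phi(b)=\frac{P'}{\lambda}\,b,\qquad \phi(\iota)\circ P_T=[\lambda]\circ\iota,
\end{equation}
where $P'/\lambda\in R$ and $[\lambda]$ has Weierstrass degree $d$.

\begin{lemm}\label{positive}
We have $b\in\Atplus$.
\end{lemm}
\begin{proof}
Suppose that $b\in\Atplus+\pi^iy$ with $i\ge0$ and $y\in\At$. By \eqref{lambda}, $\phi(\overline y)-\overline{(P'/\lambda)}\,\overline y$ lies in $\Etplus$. Since $\phi$ multiplies valuations by $d$, this forces $v_\E(\overline y)\ge0$. We conclude by induction on $i$.
\end{proof}

We now use the triples a second time. Let $\Pi\in\OO_K[T]$ be the minimal polynomial of $\alpha_0$. It is primitive of degree $\nu=v(\Pi(0))$, and we write $\Pi=\xi_1\cdots\xi_\nu$ as in theorem \ref{FF}. Let $\theta_i:\Atplus\to\OO_{C_i}$ be the quotient by $\xi_i$. The group $G$ permutes the prime ideals $(\xi_i)$. The subgroup $G'$ fixing all of them has finite index and acts on each $C_i$.

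\begin{prop}\label{rational}
For each $i$, infinitely many torsion points $z\in C_i$ of $S$ satisfy $g(z)=[\eta(g)](z)$ for all $g\in G'$.
\end{prop}
\begin{proof}
By our normalization of $(\alpha_n)$, we can embed $\overline K$ into $C_i$ so that $\theta_i(T_n)=\alpha_n$ for all $n$. Then $G'$ fixes every $K_n$.

Fix $j\ge1$, and define $\Theta:\Atplus\to\OO_{C_i^*}$ by $\Theta(y)=(\theta_i(\phi^{-l-j}y))$. As $\Theta(T)$ is a unit, $\Theta$ extends to $\At$, which is the $\pi$-adic completion of $\Atplus[1/T]$. By lemma \ref{triples}, the element $s=(s_{l+j})$ has positive valuation. It is a root of $\Theta((P^{\circ j})_T)$ but not of $\Theta((P^{\circ (j-1)})_T)$. By \eqref{lambda}, $z=\Theta(\iota)(s)$ is killed by $[\lambda^j]$ and not by $[\lambda^{j-1}]$. In particular $z$ is algebraic over $K$, so it lies in $C_i$.

An element $g\in G'$ fixes $s$ and $\Theta(\A_0)$. It multiplies $\Theta(b)$ by $\eta(g)^{-1}$, because $\phi^{-l-j}(b)/b$ is $G$-invariant. Since $\iota=\exp_S(\ell/b)$, we get $g(z)=[\eta(g)](z)$.
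\end{proof}

\section{Finiteness of the monodromy}

\begin{theo}\label{finite}
The character $\eta$ has finite order.
\end{theo}

Let $M=\End(S)[1/p]$, and let $\Fr_p$ be the Frobenius of $W(\Et)$. Let $\mathcal W$ be the group of automorphisms $\tau=\tau_0\otimes\Fr_p^i$ of $\At$, where $i\in\Z$ and $\tau_0\in\Gal(K/M)$ agrees with $\Fr_p^i$ on $W(k)$. These automorphisms commute with $G$ and $\phi$. They preserve $\Atplus$, $R_\infty$ and $\A_\infty$, and by \eqref{pole} they preserve overconvergence. For $f\in R$, let $f^\tau$ be obtained by applying $\tau_0$ to the coefficients.

We prove theorem \ref{finite} by distinguishing two cases, according to whether or not all the $\tau(T)$ lie in $\bigcup_{n<\infty}\A_n$.

\begin{lemm}\label{approx}
Let $\tau\in\mathcal W$ and $Y=\tau(T)$. Suppose that $\phi^{-\delta}(\overline Y)\in R_n/\pi$ and $Y\notin\A_n$. Then there is an integer $\gamma>\delta$ such that, for all $j\ge0$ and with $\gamma_j=\gamma+j\delta$:
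\begin{enumerate}
\item[(i)] $Y\equiv u_j\bmod\pi^{\gamma_j}$ for some $u_j\in R_{n+j}$;
\item[(ii)] there is an $\A_{n+j}$-linear form $\Lambda_j:\A_\infty\to\A_{n+j}$ with $\Lambda_j(1)=0$, $\Lambda_j(R_\infty)\subset R_{n+j}$ and $\Lambda_j(Y)=\pi^{\gamma_j}y_j$, where $y_j\in R_{n+j}$ and $v_\E(\overline y_j)$ is bounded independently of $j$.
\end{enumerate}
In particular, $Y$ lies in no $\A_{n+j}$.
\end{lemm}
\begin{proof}
The elements $[\overline T^c]$, for $c\in\Z[1/p]\cap[0,d^{-n})$, form a $\pi$-adic basis of $R_\infty$ over $R_n$ and of $\A_\infty$ over $\A_n$. Let $u$ be the coordinate of $Y$ on $1$. Write $Y=u+\pi^\gamma r$, with $r\in R_\infty$ and $\Lambda(r)\not\equiv0\bmod\pi$ for another coordinate form $\Lambda$. Since $Y=(P^\tau)^{\circ\delta}(\phi^{-\delta}Y)$, we have $\gamma>\delta$.

As $2\gamma_j>\gamma_j+\delta$, Taylor's formula gives by induction
$$\phi^j(Y)=(P^\tau)^{\circ j}(u)+\pi^{\gamma_j}r_j,\qquad r_j\equiv r\prod_{i<j}Q^\tau((P^\tau)^{\circ i}(u))\bmod\pi,$$
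with $r_j\in R_\infty$. The product lies in $R_n$, and its reduction has valuation $O(d^j)$. Take $u_j=\phi^{-j}((P^\tau)^{\circ j}(u))$ and $\Lambda_j=\phi^{-j}\circ\Lambda\circ\phi^j$.
\end{proof}

\begin{prop}\label{unstable}
If $\tau(T)\notin\bigcup_{n<\infty}\A_n$ for some $\tau\in\mathcal W$, then $\eta(I)$ is finite.
\end{prop}
\begin{proof}
We first show that $b'/b$ is overconvergent. Since $\tau$ fixes the values of $\eta$, the element $f=\tau(b)/b$ lies in $W_K(\E^{\rm alg})^G=\A_\infty$. Both $f$ and $1/f$ are overconvergent, by lemma \ref{positive} and \eqref{pole}. Apply lemma \ref{approx} with $n$ large, and define
$$\psi_j:\A\to\At,\qquad\psi_j(y)=\sum_i\tau(y^{[i]})(u_j-Y)^i.$$
This is a $G$-equivariant ring homomorphism which sends $y\in R$ to $y^\tau(u_j)$. So it maps $\A_0$ into $\A_{n+j}$, and $\A$ into $\phi^{-n-j}\A$. The elements $\psi_j(b)/b$ and $\psi_j(b')/b$ are $G$-invariant, hence they lie in $\A_{n+j}$. Moreover
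$$f\equiv\frac{\psi_j(b)}b+\frac{\psi_j(b')}b\,(Y-u_j)\bmod\pi^{2\gamma_j}.$$
Applying $\Lambda_j$ gives $\Lambda_j(f)\equiv\pi^{\gamma_j}y_j\tau(b')/b\bmod\pi^{2\gamma_j}$. By \eqref{inter}, $\Lambda_j$ does not increase $\pol_i$. Therefore
$$\pol_{\gamma_j}(\tau(b')/b)\le\pol_{2\gamma_j}(f)+\pol_{\gamma_j}(1/y_j)=O(\gamma_j).$$
As the $\gamma_j$ form an arithmetic progression, $\tau(b')/b$ is overconvergent. Dividing by $f$ and applying $\tau^{-1}$ proves the claim.

Write $b'/b=\sum_{i\in\Z} c_iT^i$. By \eqref{inter}, $v(c_{-i})$ grows at least linearly as $i\to+\infty$. So $Z=\sum_{i\le-2}c_iT^{i+1}/(i+1)$ lies in $\A_0[1/p]$. For large $N$, the unit $b_0=b^{p^N}\exp(-p^NZ)$ is defined and satisfies $Tb_0'/b_0\in R$.

Let $q=|k|$, and let $\psi$ be the $\OO_K$-linear lift to $\A$ of the $q$-th power map such that $\psi(T)=T^q$. It commutes with $G$, so $u=\psi(b_0)/b_0\in\A_0^\times$, and $Tu'/u\in R$. In the decomposition
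$$\A_0^\times=T^\Z\times R^\times\times(1+\pi T^{-1}\OO_K\langle T^{-1}\rangle),$$
the last component of $u$ is therefore $1$. So $u=cT^i\psi(w)/w$ with $c\in\OO_K^\times$, $i\in\Z$ and $w\in1+TR$. The element $z=(b_0/w)^{q-1}T^{-i}$ satisfies $\psi(z)=c^{q-1}z$, whence $Tz'/z=q\,\psi(Tz'/z)$ and $z'=0$. Thus $I$ fixes $z$, and $\eta^{p^N(q-1)}$ is trivial on $I$.
\end{proof}

\begin{prop}\label{stable}
If $\tau(T)\in\bigcup_{n<\infty}\A_n$ for all $\tau\in\mathcal W$, then $\eta(I)$ is finite.
\end{prop}
\begin{proof}
By \eqref{inter}, $\mathcal W$ preserves $\bigcup_{n<\infty}R_n$. Let $\pi_M$ be a uniformizer of $M$, and let $k_M$ be its residue field, of cardinality $q_M$. The inertia subgroup $J$ of $\Gal(K/M)$ is a subgroup of $\mathcal W$, and
$$\W:=(\Atplus)^J=\OO_M\otimes_{W(k_M)}W(\Etplus).$$
The $q_M$-Frobenius $\Fr_M$ of $\W$ is the restriction of an element of $\mathcal W$. Let $\Nm:\Atplus\to\W$ be the norm. It preserves primitive elements and their degrees, the degree in $\W$ being measured with $\pi_M$. By theorem \ref{FF}, if $\xi\in\Atplus$ is primitive of degree one, then $\W\cap(\xi)$ is generated by any of its primitive elements of degree one, for instance by $\Nm(\xi)$.

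\emph{Step 1: a power of Frobenius preserves $R$.} Let $q=q_M^a\ge d^\delta$ be a power of $|k|$, and let $\Fr_q\in\mathcal W$ be the $\OO_K$-linear $q$-Frobenius. Lemma \ref{approx} with $n=0$ shows that $\Fr_q(T)\in\A_0$. So $\Fr_q(T)=\Phi(T)$, where $\Phi\in T\cdot R$ commutes with $P$ and $\overline\Phi=T^q$. We then have $\Fr_q(T_n)=\Phi(T_n)$ for all $n$.

By \eqref{lambda}, $\mu=\Phi'b/\Fr_q(b)$ is fixed by $\phi$. Hence $\mu'=P'\phi(\mu')$, which forces $\mu'=0$. By lemma \ref{endo}, $\mu\in\End(S)$ and $[\mu]\equiv t^q\bmod\pi$.

\emph{Step 2: we have $[M:\Qp]=\hgt(S)$.} Let $\mathcal R$ be the ring of those $y\in\W$ such that $\Fr_M^i(y)\in R_n$ for all $i\ge0$. By step 1, we can choose $n$ so that $\mathcal R$ contains $\Nm(T)$, which is a nonconstant series in $T_n$. The ring $\mathcal R$ is stable under $\Fr_M$ and under $y\mapsto(\Fr_M(y)-y^{q_M})/\pi_M$. By induction on $i$, the derivative of $\Fr_M^i(y)$ with respect to $T_n$ is therefore divisible by $\pi_M^i$ for all $y\in\mathcal R$.

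Take $y=\Nm(T)$ and $i=aj$, and let $j\to\infty$. We get $v(\mu)=v(\Phi')\ge av(\pi_M)$. The Weierstrass degree of $[\mu]$ is $q_M^a=p^{\hgt(S)v(\mu)/v(p)}$, so $[M:\Qp]\ge\hgt(S)$, as required.

\emph{Step 3: Lubin-Tate periods.} Let $\LT$ be the Lubin-Tate group with $[\pi_M]=\pi_Mt+t^{q_M}$. By step 2, $S$ is isogenous to a group with endomorphism ring $\OO_M$ \cite[\S3]{Lub67}, and such a group is isomorphic to $\LT$ over $\Ob$ \cite[\S4.3]{Lub64}. Choose an isogeny $\vartheta:S\to\LT$ over $\Ob$. Put
$$c=\vartheta'(0),\qquad b_1=b/c,\qquad \eta_1(g)=\eta(g)g(c)/c\in\OO_M^\times.$$
Then $g(b_1)=\eta_1(g)^{-1}b_1$, and $\eta_1=\eta$ on $I$. The homomorphisms $\Fr_q(\vartheta)\circ[\mu]$ and $[\pi_M^a]\circ\vartheta$ have the same reduction, so they are equal. Hence
\begin{equation}\label{b1}
\Fr_q(b_1)=\pi_M^{-a}\,\Phi'\,b_1.
\end{equation}

Applying $\vartheta$ to the points of proposition \ref{rational}, we see that $G'$ acts on the torsion of $\LT$ in $C_i$ through $\eta_1$. The construction of \cite[\S9.2]{Col02} then gives $u_i\in\W$ such that $\theta_i(u_i)$ is a nonzero root of $[\pi_M]$ and
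$$u_i(0)=0,\qquad \Fr_M(u_i)=[\pi_M](u_i),\qquad g(u_i)=[\eta_1(g)](u_i)\quad(g\in G').$$
The element $\zeta_i=\Fr_M(u_i)/u_i=\pi_M+u_i^{q_M-1}$ is primitive of degree one and is killed by $\theta_i$. So it is a unit times $\Nm(\xi_i)$.

Now let $y\in\W^G$ be a unit $\epsilon$ times a product of $N$ factors of the form $\Fr_M^j(\zeta_i)$. Choose $w\in\W^\times$ with $\Fr_M(w)=\epsilon w$. The product $z$ of $w$ and of the corresponding $\Fr_M^j(u_i)$ satisfies $\Fr_M(z)=yz$. This equation determines $z$ up to a scalar in $M$, so $G$ acts on its solutions by a character $\chi_y$. For $g\in G'$, applying the map $\Atplus\to\Ob$ to $g(z)/z$ gives $\chi_y(g)=\eta_1(g)^Ng(w(0))/w(0)$. Hence
\begin{equation}\label{chi}
\chi_y=\eta_1^N\ \text{ on } G'\cap I,\ \text{ and on all of $G'$ if } y(0)=\pi_M^N.
\end{equation}

\emph{Step 4: a functional equation.} Take $y=\pi_M^\nu\Nm(\Pi)/\Nm(\Pi(0))$, which is a unit times $\zeta_1\cdots\zeta_\nu$, and let $z$ be as in step 3. For $n$ large, we can write
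$$\prod_{i<a}\Fr_M^i(y)=\pi_M^{a\nu}D(T_n),\qquad D\in R[1/p],\quad D(0)=1.$$
We have $\Fr_q(z)=\pi_M^{a\nu}D(T_n)z$. The multiplier is a unit of $\A_n$, so this equation has a unit solution in $\phi^{-n}\A$. Since $\At^{\Fr_q=1}\subset\Ob$, we get $z\in\phi^{-n}\A$.

By \eqref{chi}, $G$ acts on $\phi^{-n}(b_1)^\nu z$ by a character which is trivial on $G'$, hence of finite order $N$. By lemma \ref{positive} and \eqref{inter}, the $N$-th power of this element is $f(T_n)$ for some nonzero $f\in R[1/p]$. By \eqref{b1},
\begin{equation}\label{fe}
f\circ\Phi=(\Phi')^{\nu N}D^Nf.
\end{equation}

\emph{Step 5: conclusion.} Let $s=\ord_0(f)$, and let $\beta T^i$ be the lowest term of $\Phi$. The lowest terms in \eqref{fe} give $(s-\nu N)(i-1)=0$ and $\beta^s=(i\beta)^{\nu N}$. If $i>1$, then $i^{\nu N}=1$, which is absurd. So $i=1$, and $s=\nu N$ because $v(\beta)>0$.

Let $\Psi=\Phi/T$, and take $j$ so large that no root of $\Psi\circ\Phi^{\circ j}$ is a root of $f$. Iterating \eqref{fe} gives
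$$f\circ\Phi^{\circ(j+1)}=\big((\Phi^{\circ(j+1)})'\big)^{\nu N}\,f\,\prod_{i\le j}(D\circ\Phi^{\circ i})^N.$$
At a root of $\Phi^{\circ(j+1)}$ of multiplicity $e$, the left-hand side vanishes to order $e\nu N$ and the first factor on the right to order $(e-1)\nu N$. So every root of $\Psi\circ\Phi^{\circ j}$ is a root of some $D\circ\Phi^{\circ i}$.

The element $y_1=\Psi(\Phi^{\circ j}(T_n))$ is primitive of degree $v(\beta)$. By what precedes, each of its prime factors divides some $\Fr_M^{j'}(\zeta_i)$. So $\Nm(y_1)$ is a unit times a product of $v(\beta)$ such elements, and \eqref{chi} applies to it. On the other hand, the $G$-invariant element
$$z_1=\prod_{i<a}\Fr_M^i\big(\Nm(\Phi^{\circ j}(T_n))\big)$$
satisfies $\Fr_M(z_1)=\Nm(y_1)z_1$. So $\chi_{\Nm(y_1)}=1$, and $\eta^{v(\beta)}$ is trivial on $G'\cap I$.
\end{proof}

Since $\eta(G)=\eta(I)$, propositions \ref{unstable} and \ref{stable} prove theorem \ref{finite}.

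\section{Isogenies}

We use the following theorem of Serre and Sen; see \cite[Thm. 3 and the remark after it]{Sen73} and \cite[Thm. 1.1]{Ber18}.

\begin{theo}\label{open}
Let $S$ be a formal group of finite height over $\OO_K$, all of whose endomorphisms are defined over $\OO_K$, and let $M=\End(S)[1/p]$. The image of $\Gal(\overline K/K)$ in $\GL_M(V_pS)$ is open.
\end{theo}

We identify $V=V_pS$ with the group of sequences $(t_n)$ of torsion points such that $[\lambda](t_{n+1})=t_n$.

\begin{lemm}\label{kummer}
Let $S$ act on the open unit disk by a series $x\oplus t\in\OO_K[\![x,t]\!]$. Let $P_1\in T\cdot R$ have Weierstrass degree $d$ and satisfy $P_1(x\oplus t)=P_1(x)\oplus[\lambda](t)$. Let $y=(y_n)$ be a $P_1$-consistent sequence of points with trivial stabilizers, such that $y_0\oplus t\ne0$ for every torsion point $t$. Then only finitely many torsion points of $S$ have degree below a given bound over $K(y_0,y_1,\dots)$.
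\end{lemm}
\begin{proof}
The fiber of $P_1^{\circ n}$ through $y_n$ is $y_n\oplus\ker[\lambda^n]$. So $\mathcal G=\Gal(\overline K/K(y_0))$ acts on $y\oplus V$ by affine maps.

Suppose that its image contains no nontrivial translation. By theorem \ref{open}, the image then has a central element whose linear part is a nontrivial homothety. The unique fixed point of this element is fixed by $\mathcal G$. It is thus a backward orbit of $P_1$ contained in $K(y_0)$, so it is zero. This contradicts the hypothesis.

The translations in the image therefore form a nonzero closed subgroup of $V$ which is stable under $\mathcal G$. By theorem \ref{open}, this subgroup is open. So the stabilizer of $y$ and the kernel of $\mathcal G\to\GL(V)$ generate a subgroup of finite index. In other words, $K(y_0,y_1,\dots)\cap K(S[p^\infty])$ is finite over $K$. The torsion points in question thus have bounded degree over $K$, and there are finitely many such points.
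\end{proof}

Let $N$ be the order of $\eta$. By lemma \ref{positive}, $B=b^N$ lies in $R$, and $B\circ P=(P'/\lambda)^NB$. For a point $z$ of the disk, put $w(z)=1-\ord_z(B)/N$. Then $w(z)\le1$, with equality for all but finitely many $z$, and
\begin{equation}\label{weight}
w(z)=\deg_z(P)\cdot w(P(z)),
\end{equation}
where $\deg_z$ is the local degree. Let $\partial=b\frac{\mathrm d}{\mathrm dT}$. By \eqref{iota}, we have
\begin{equation}\label{flow}
T\oplus t:=T+\iota^{\circ-1}(t)=\sum_{i\ge0}\frac{\log_S(t)^i}{i!}\,\partial^i(T)\in\A[\![t]\!].
\end{equation}

\begin{lemm}
The series $P$ has a nonzero root.
\end{lemm}
\begin{proof}
Suppose not. Every $z\ne0$ has an infinite forward orbit, so \eqref{weight} forces $\deg_z(P)=1$. Thus $TP'/(\lambda P)$ is a unit of $R$, which we write as $c\,\phi(u)/u$ with $c\in\OO_K^\times$ and $u\in1+TR$. The element $y=b/(Tu)$ satisfies $\phi(y)=cy$, so $y'/y=P'\phi(y'/y)$ and $y$ is constant. It is fixed by $g_0$, hence $b\in T\cdot R^\times$.

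The coefficients of \eqref{flow} then lie in $TR[1/p]\cap\A=TR$. So \eqref{flow} defines an action of $S$ on the disk, with $x\oplus t-x=xt\cdot\text{unit}$. By \eqref{lambda}, lemma \ref{kummer} applies to $P$ and $(\alpha_n)$. A conjugate of $\alpha_n$ over $K_0$ which lies in $K_n$ is $\alpha_n\oplus t$ for a unique torsion point $t$, and $t\in K_n$ by uniqueness. This contradicts (2).
\end{proof}

Every point $z$ now has a backward orbit containing infinitely many points. By \eqref{weight}, $w(z)=1/e(z)$ for an integer $e(z)\ge1$. Put $e=e(0)$; it divides $N$. Since $w(0)\ne0$, we have $P'(0)\ne0$.

Let $L=T+\cdots$ be Lubin's logarithm of $P$. It converges on the disk and satisfies $L\circ U=U'(0)L$ for every $U\in T\cdot R$ commuting with $P$ \cite[\S\S1--2]{Lub94}. For such $U\ne0$, the series $B_1=L^{e-1}/(L')^e$ satisfies
\begin{equation}\label{B1}
B_1\circ U=(U')^eB_1/U'(0).
\end{equation}
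Thus $B/B_1^{N/e}$ is a unit of $K[\![T]\!]$ and an eigenvector of $f\mapsto f\circ P$, so it is a scalar. The meromorphic function $B_1$ is therefore holomorphic and bounded, that is, $B_1\in R[1/p]$. Now $c=b^e/B_1$ is algebraic over $K$, hence constant. It is fixed by $g_0$, so it lies in $K$. We conclude that
$$N=e,\qquad B=cB_1,\qquad\lambda^e=P'(0),\qquad\eta(G)=\mu_e\subset\End(S)^\times,$$
where $\mu_e$ is the group of $e$-th roots of unity.

\begin{prop}\label{isogeny}
The series $h(t)=L^{\circ-1}\big(c\,(\log_S(t)/e)^e\big)$ lies in $t\cdot\OO_K[\![t]\!]$. It has Weierstrass degree $e$, is invariant under $\mu_e$, and satisfies $P\circ h=h\circ[\lambda]$. Property (b) of theorem \ref{main} holds, and $\alpha_0$ is a root of an iterate of $P$.
\end{prop}
\begin{proof}
The invariance and the equation $P\circ h=h\circ[\lambda]$ follow from the definition of $h$.

The field $\Frac(R)(b)$ is cyclic of degree $e$ over $\Frac(R)$, and $G$ surjects onto its Galois group. Above a point $z$ of the disk, it embeds into $\overline K(\!(X)\!)$, where $X^{e(z)}=T-z$. There $b$ is a unit times $X^{e(z)-1}$, so $\partial$ preserves $\overline K[\![X]\!]$. The coefficients $D_i$ of \eqref{flow} thus have no poles, and they are integral over $R[1/p]$. All their conjugates lie in $\A$. Their characteristic polynomials therefore have coefficients in $R[1/p]\cap\A=R$, and the values $D_i(0)$ above $z=0$ are integral over $\OO_K$.

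Above $0$, a suitable root $Z=e(L/c)^{1/e}$ is a local coordinate with $\partial Z=1$, and $T=L^{\circ-1}(c(Z/e)^e)$. By \eqref{flow}, $\sum_i D_i(0)t^i=h(t)$. So $h$ is integral, and moreover $(h')^e=(B\circ h)(\log_S')^e$.

If $v(h)>0$, then $v(P\circ h)>v(h)=v(h\circ[\lambda])$, which is impossible. So $\overline h\ne0$, and then $\overline h{}'\ne0$ because $\overline B\neq0$. If $h(s)=0$ with $s\ne0$, then $\log_S(s)=0$ and $h(t+_Ss)=h(t)$. As $(t+_Ss)-t$ is a unit times $s$, this gives $h'\equiv0\bmod s$, a contradiction. Hence $h$ has Weierstrass degree $e$, and its fibers are the $\mu_e$-orbits.

Let $U\ne0$ commute with $P$. As for $h$, we have $\overline U\ne0$, so $f\mapsto f\circ U$ extends to an endomorphism $\psi$ of $\A$. By \eqref{B1}, $\mu=U'b/\psi(b)$ satisfies $\mu^e=U'(0)$. By lemma \ref{endo} we have $\mu\in\End(S)$, and $U\circ h=h\circ[\mu]$.

Finally, as the fibers of $h$ are finite and nonempty, $(\alpha_n)$ lifts to a $[\lambda]$-consistent sequence $(y_n)$. A conjugate of $\alpha_n$ over $K_0$ has the form $h(y_n+_St)$ with $[\lambda^n](t)=0$. If it lies in $K_n$, then $t$ has degree at most $e$ over $K(y_n)$. By (2) and lemma \ref{kummer}, applied to the action of $S$ on itself, $y_0$ is a torsion point. So $\alpha_0$ is a root of an iterate of $P$.
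\end{proof}

\section{The criterion and Lubin's conjecture}

In this section, $K$ is again the original field and (1) and (2) are no longer assumed.

\begin{lemm}\label{commuting}
Suppose that $P$ commutes with a series $U$ as in conjecture \ref{conj}. Then (1) holds, there are $P$-consistent sequences of roots of iterates of $P$, and each of them satisfies (2).
\end{lemm}
\begin{proof}
The lowest terms of $P\circ U=U\circ P$ show that $P'(0)\ne0$, so $P$ has a nonzero root. Condition (1) is \cite[Thm. 6.3 and Cor. 6.2.1]{Lub94}.

Normalize $(\alpha_n)$ as in \S 2. Since $U$ permutes the roots of each iterate of $P$, we can replace it by an iterate which fixes $\alpha_0$. The $U$-orbit of $\alpha_n$ then consists of conjugates of $\alpha_n$ lying in $K_n$. If these orbits had bounded size, some iterate of $U$ would fix every $\alpha_n$, and so it would be the identity.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
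Assume (1) and (2). Proposition \ref{isogeny} gives all the conclusions except (c), with $E$ the enlarged field of \S 3.

To prove (c), let $\mathcal G\subset\GL_M(V)$ be the image of $\Gal(\overline K/E')$, and let $y=(y_n)\in V$ lift $(\alpha_n)$. Identify the torsion of $S$ with $V/T_pS$, so that $y_n$ is the class of $\lambda^{-n}y$. Note that $|\OO_M/\lambda|=d^{1/r}$. By theorem \ref{open}, $\mathcal G\cap M^\times$ is open in $\OO_M^\times$. It is central in $\mathcal G$, so it preserves $E'(\alpha_n)$. The orbit of $y_n$ under this group has size at least a constant times $d^{n/r}$. As $h$ has finite degree, the lower bound follows.

For the upper bound, suppose that $h(y')\in E'(\alpha_n)$ for a conjugate $y'$ of $y_n$. If $g\in\mathcal G$ fixes $y$, then $gy'\in\mu_ey'$, so $g^e$ fixes $y'$. By theorem \ref{open}, these elements $g^e$ include every $1+X$ with $X\in\End_M(V)$ small and $Xy=0$. Hence $y'$ lies in the image of $My+p^{-c}T_pS$, with $c$ independent of $n$. It is also killed by $\lambda^{n+O(1)}$. This leaves $O(d^{n/r})$ possibilities.

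Conversely, suppose that $P\circ h=h\circ P_S$ over $E$, and that $\alpha_0$ is a root of an iterate of $P$. Then $P_S$ has Weierstrass degree $d$, so $S$ has infinitely many torsion points and its height is finite. The reduction of $P_S$ is purely inseparable of degree $d$. Inseparable degrees multiply under composition, so (1) holds.

The roots of $h$ form a finite $P_S$-stable set, so they are torsion points. Thus $(\alpha_n)$ lifts to a sequence of torsion points. After enlarging $E$, the argument for the lower bound above gives (2) over $E$. By the direct implication, we may then assume that $h$ satisfies (a), with a group $\mu_e$. In that case $\OO_E[\![t]\!]^{\mu_e}=\OO_E[\![h]\!]$, so $h\circ[1+p]=U\circ h$ for an integral series $U$ commuting with $P$. Since $U=L^{\circ-1}((1+p)^eL)$, its coefficients lie in $\OO_K$. Lemma \ref{commuting} gives (2) over $K$.
\end{proof}

Corollary \ref{coro} follows from lemma \ref{commuting} and theorem \ref{main}.

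\begin{proof}[Proof of theorem \ref{LT}]
Under (i), we have just seen that $(\alpha_n)$ lifts to torsion points. These generate an abelian extension of any field over which $\End(S)$ is defined, which gives (ii). It is clear that (ii) implies (iii). As $[E(\alpha_n):E]$ is eventually a constant times $d^n$, (iii) implies (iv).

Assume (iv). Then (1) holds by proposition \ref{sep}, so theorem \ref{main} applies over $E$. By (c) and \eqref{basechange}, the integer $d^{1/r}$ exceeds $d-1$. Hence $r=1$. By \cite[\S3]{Lub67}, there is an isogeny from a Lubin-Tate group to $S$. Composing it with $h$ gives (i).
\end{proof}

\section{An example with separable reduction}

We now prove theorem \ref{example}. Fix an integer $c\ge2$ prime to $p$. Let $X=\F_p(\!(u)\!)$ and $Y=X(y_0,y_1,\dots)$, where $y_j^p-y_j=u^{-c^j}$. The extensions $X(y_j)/X$ have the distinct ramification breaks $c^j$. So $Y/X$ is totally ramified and arithmetically profinite, with group $\prod_j\Z/p\Z$.

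Define $f:Y\to Y$ by $f(u)=u^c$ and $f(y_j)=y_{j+1}$. The extension $Y/f^n(Y)$ is separable of degree $(cp)^n$. It has at least $p^n$ automorphisms, obtained by translating $y_0,\dots,y_{n-1}$ by elements of $\F_p$.

The field of norms is functorial and unchanged by a finite change of the base field. It preserves finite separable extensions, their degrees and their Galois groups \cite[\S\S2--3]{Win83}. So $f$ induces an endomorphism $T\mapsto\overline P(T)$ of the field of norms $\F_p(\!(T)\!)$ of $Y/X$, with $\ord(\overline P)=cp$ and $\overline P{}'\ne0$. Moreover, at least $p^n$ invertible series $\overline H$ satisfy $\overline P{}^{\circ n}\circ\overline H=\overline P{}^{\circ n}$.

Let $P\in T\cdot\Z_p[\![T]\!]$ be any lift of $\overline P$. It fails (1), so by the proof of theorem \ref{main} it does not come from a formal group. Let $(\alpha_n)$ be $P$-consistent, and drop enough terms that it is normalized and $\ord(\overline P{}')v(\alpha_0)<1/3$. Then $\ord((\overline P{}^{\circ n})')v(\alpha_n)<1/3$ for all $n$.

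Lift each $\overline H$ to $H\in T\cdot\Z_p[\![T]\!]$. The point $x=H(\alpha_n)$ satisfies $v(P^{\circ n}(x)-\alpha_0)\ge1$ and $v((P^{\circ n})'(x))<1/3$. By Hensel's lemma, $P^{\circ n}-\alpha_0$ has a root $x_H\in K_n$ with $v(x_H-x)>2/3$. For $\overline H_1\ne\overline H_2$, the order of $\overline H_1-\overline H_2$ is at most that of the different $(\overline P{}^{\circ n})'$. Hence $v(H_1(\alpha_n)-H_2(\alpha_n))<1/3$, and $x_{H_1}\ne x_{H_2}$. So $K_n$ contains at least $p^n$ conjugates of $\alpha_n$, which proves the theorem. \qed

\begin{thebibliography}{Deb26}

\bibitem[Ber16]{Ber16} L.~Berger, \emph{Iterated extensions and relative Lubin-Tate groups}, Ann. Math. Qu\'e. \textbf{40} (2016), 17--28.

\bibitem[Ber17]{Ber17} L.~Berger, \emph{Lubin's conjecture for full $p$-adic dynamical systems}, Publ. Math. Besan\c con Alg\`ebre Th\'eorie Nr. \textbf{2016} (2017), 19--24.

\bibitem[Ber18]{Ber18} L.~Berger, \emph{Rigidity and unlikely intersections for formal groups}, arXiv:1811.05824.

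\bibitem[Ber19]{Ber19} L.~Berger, \emph{Nonarchimedean dynamical systems and formal groups}, Proc. Amer. Math. Soc. \textbf{147} (2019), 1413--1419.

\bibitem[CD15]{CD15} B.~Cais and C.~Davis, \emph{Canonical Cohen rings for norm fields}, Int. Math. Res. Not. (2015), 5473--5517.

\bibitem[Col02]{Col02} P.~Colmez, \emph{Espaces de Banach de dimension finie}, J. Inst. Math. Jussieu \textbf{1} (2002), 331--439.

\bibitem[Cre87]{Cre87} R.~Crew, \emph{$F$-isocrystals and $p$-adic representations}, Algebraic geometry (Bowdoin, 1985), Proc. Sympos. Pure Math. \textbf{46}, part 2 (1987), 111--138.

\bibitem[Deb26]{Deb26} M.~Debaisieux, \emph{Lubin's conjecture for height-one $p$-adic dynamical systems}, arXiv:2607.03257.

\bibitem[DH93]{DH93} A.~Douady and J.~H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. \textbf{171} (1993), 263--297.

\bibitem[dS85]{dS85} E.~de~Shalit, \emph{Relative Lubin-Tate groups}, Proc. Amer. Math. Soc. \textbf{95} (1985), 1--4.

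\bibitem[FF18]{FF18} L.~Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[Kis06]{Kis06} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Algebraic geometry and number theory, Progr. Math. \textbf{253} (2006), 459--496.

\bibitem[Laz55]{Laz55} M.~Lazard, \emph{Sur les groupes de Lie formels \`a un param\`etre}, Bull. Soc. Math. France \textbf{83} (1955), 251--274.

\bibitem[Li97]{Li97} H.-C. Li, \emph{Isogenies between dynamics of formal groups}, J. Number Theory \textbf{62} (1997), 284--297.

\bibitem[LT66]{LT66} J.~Lubin and J.~Tate, \emph{Formal moduli for one-parameter formal Lie groups}, Bull. Soc. Math. France \textbf{94} (1966), 49--59.

\bibitem[Lub64]{Lub64} J.~Lubin, \emph{One-parameter formal Lie groups over $\mathfrak p$-adic integer rings}, Ann. of Math. \textbf{80} (1964), 464--484.

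\bibitem[Lub67]{Lub67} J.~Lubin, \emph{Finite subgroups and isogenies of one-parameter formal Lie groups}, Ann. of Math. \textbf{85} (1967), 296--302.

\bibitem[Lub94]{Lub94} J.~Lubin, \emph{Nonarchimedean dynamical systems}, Compositio Math. \textbf{94} (1994), 321--346.

\bibitem[Poy22]{Poy22} L.~Poyeton, \emph{Formal groups and lifts of the field of norms}, Algebra Number Theory \textbf{16} (2022), 261--290.

\bibitem[Poy24]{Poy24} L.~Poyeton, \emph{A criterion for Lubin's conjecture}, Rend. Sem. Mat. Univ. Padova (2024), doi:10.4171/RSMUP/161; arXiv:2309.14926.

\bibitem[Rib79]{Rib79} K.~Ribet, \emph{Kummer theory on extensions of abelian varieties by tori}, Duke Math. J. \textbf{46} (1979), 745--761.

\bibitem[Sen73]{Sen73} S.~Sen, \emph{Lie algebras of Galois groups arising from Hodge-Tate modules}, Ann. of Math. \textbf{97} (1973), 160--170.

\bibitem[Ser79]{Ser79} J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics \textbf{67}, Springer, 1979.

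\bibitem[Spe18]{Spe18} J.~Specter, \emph{The crystalline period of a height one $p$-adic dynamical system}, Trans. Amer. Math. Soc. \textbf{370} (2018), 3591--3608.

\bibitem[Win83]{Win83} J.-P. Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 59--89.

\end{thebibliography}
\end{document}
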